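\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{condition}[theorem]{Condition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\sk}{\mathsf k}
\newcommand{\e}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\gap}{gap}

\begin{document}
\title{Multiscale analysis of absorption distributions and extended states for the Anderson model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

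\begin{abstract}
We prove that the Anderson model on $\Z^d$, $d\ge3$, with a sufficiently weak Gaussian potential has purely absolutely continuous spectrum in any given compact interval inside the free band that avoids the band centre. We also bound the conductivity from below, so that wave packets spread at least diffusively for all large times. The potential is revealed gradually, and its unrevealed part is replaced by an absorbing self-energy. We propagate a smoothed and a non-smoothed estimate for the law of the point where a wave is absorbed. Rare bad regions are first replaced by good ones, and are restored at a much later scale.
\end{abstract}

\section{Introduction}

We study the Anderson Hamiltonian
\[
(H\psi)(x)=(H_0\psi)(x)+\lambda g_x\psi(x),\qquad (H_0\psi)(x)=\sum_{|y-x|=1}\psi(y),
\]
on $\ell^2(\Z^d)$, $d\ge3$. The $g_x$ are independent standard Gaussian variables, and $\lambda>0$ is small but fixed. The spectrum of $H_0$ is $[-2d,2d]$. We write $R(z)=(H-z)^{-1}$.

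The model goes back to \cite{An}. Localization at strong disorder or extreme energies is well understood; see \cite{FS,AM} and the book \cite{AW}. The extended states conjecture asserts that absolutely continuous spectrum survives weak disorder when $d\ge3$. It is the first problem in Simon's list \cite{Si}, where it is stated for the uniform distribution. Its analogue holds on trees \cite{Kl}, and a diffusive phase exists in a related sigma model \cite{DSZ}. On the lattice, Erd\H os, Salmhofer and Yau \cite{ESY} proved diffusion up to times $\lambda^{-2-\kappa}$ for a small $\kappa>0$. Black, Drogin and Hern\'andez \cite{BDH} gave a different approach to this regime through self-consistent equations. For band matrices, delocalization is known when the system size is at most a power of the band width \cite{YY,DYYY}. A classical analogue was followed to superpolynomial times in \cite{EGH}. In these results on diffusion and band matrices, the accessible scale is finite once the coupling is fixed. The subject is moving quickly, and this account may miss recent announcements. Our proof relies on none of these results.

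Our aim is to prove the conjecture for Gaussian potentials, together with a diffusive lower bound on transport. The latter does not follow from the general bounds for absolutely continuous spectrum, which give a mean square displacement of order $T^{2/d}$ only \cite{La}.

Our use of an induction on scales with rare bad regions follows the work of Bolthausen and Zeitouni \cite{BZ} on exit laws of random walks in random environments. They carry two estimates through the scales, one with smoothing and one without, each of which is needed to renew the other. They handle bad regions by analyzing a ``goodified'' environment and then treating the true one as a perturbation of it. Our argument has a similar structure, and concerns the law of the point at which a wave leaves the system through a weak absorber. The smoothed estimate compares the Dirichlet form of this law with that of simple random walk. The non-smoothed estimate bounds its $\ell^2$ norm. At each step, half of the absorber is exchanged for random potential. A bad region is restored only when the number of its sites is a tiny power of the current scale. It is then a perturbation of small rank, and can be controlled whatever its strength.

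Several other tools are borrowed. Exchanging self-energy for Brownian noise is the method of characteristics of random matrix theory \cite{vSW,YY}. Resolvent bounds in $\ell^4$ and matrix concentration were used for the Anderson model in \cite{BDH}. Controlling a random Dirichlet form relative to itself is an idea from spectral sparsification \cite{SS}, and trace exponentials are the usual tool for matrix martingales \cite{Tr}. Postponing the repair of clustered errors is familiar from \cite{Ga}. The final argument for purity follows \cite{JL}.

Section \ref{s2} contains the notation, the induction step and the main results. Section \ref{s3} introduces the perturbation expansion and the goodified noise. The smoothed estimate is treated in Section \ref{s4}, the non-smoothed ones in Section \ref{s5}, and bad regions in Section \ref{s6}. Sections \ref{s7} and \ref{s8} complete the proofs. The estimates for $H_0$ that start the induction are in the appendix.

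\section{Basic notation and main results}\label{s2}

Fix a compact interval $I\subset(-2d,2d)\setminus\{0\}$ of positive length, and $E\in I$. Put $m^0=(H_0-E-i0)^{-1}_{00}$ and $w^0=\Im m^0$. Both $|m^0|$ and $1/w^0$ are bounded on $I$; see the appendix.

\medskip\noindent\textbf{Scales and sets:} The initial scale $s_0$ is a small number. For $0<s\le s_0$ we set
\[
\e=s^\beta,\qquad \beta=\frac1{400d},\qquad \bar Y=\e^{48}/s,\qquad K=\e^{-1/4},
\]
and let $\rho=\rho(s)$ be the power of two in $[s^{-5},2s^{-5})$. Note that $s^{1/3}\le\e^{400}$. We work on $\T=(\Z/L\Z)^d$, where $L\ge32\rho$ is a power of two. A \emph{box} is a cube $Q$ of the dyadic partition with side $\rho$, and $Q^+$ is the concentric cube of side $3\rho$. For $A\subset\T$, consider the graph formed by the edges with at least one end outside $A$. The largest diameter of its components is denoted by $\gap(A)$.

\medskip\noindent\textbf{Media:} A \emph{medium} consists of a real potential $U$ on $\T$, a set $A\subset\T$ of \emph{open} sites, and numbers $\sigma_x\ge0$, $m_x\in\mathbb C$ for $x\in A$, with $|m_x-m^0|\le w^0/2$. One should think of $\sigma_x$ as the variance not yet revealed at $x$. We put $w_x=\Im m_x$ and
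\[
G=(H_0+U-E-\Sigma)^{-1},\qquad \Sigma=\operatorname{diag}(\sigma_xm_x1_A(x)).
\]
The energy is real, and there is no absorption outside $A$.

\medskip\noindent\textbf{Functions and kernels:} Unless stated otherwise, matrices are restricted to $A\times A$, and sums and $\ell^p$ norms are taken over $A$. We write $\|\cdot\|$ for the $\ell^2$ norm and its operator norm, $G_x=(G_{xy})_{y\in A}$, and $u\cdot u'$ for the pointwise product. For $x,y\in A$, let
\[
\delta_x=G_{xx}-m_x,\qquad P_{xy}=|G_{xy}|^2,\qquad B_{xy}=(G_{xy})^2,\qquad Y_x=\sum_y(P_{xy})^2 .
\]
By (\ref{ward}) below, $y\mapsto\sigma_yw_yP_{xy}/\Im G_{xx}$ is a probability distribution. This is the absorption distribution from $x$. For real $F$, define
\[
\cK(F)=\frac12\sum_{x,y}w_xw_yP_{xy}(F_x-F_y)^2,\qquad
\cL_{\alpha,\kappa}(F)=\min_{f:\T\to\mathbb R}\big\{\alpha\|w\cdot(F-f)\|^2+\kappa\|\nabla f\|^2\big\}.
\]
Here $\|\nabla f\|^2$ is the sum of the squared increments over \emph{all} edges of $\T$.

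\begin{condition}
A medium satisfies $\operatorname{Cond}(s,a)$ if $\sigma_x=s$ on $A$,
\begin{equation}\label{c1}
\|\delta\|_\infty\le\e^{24},\qquad \max_xY_x\le\bar Y,\qquad s\|B\|\le\e^4,
\end{equation}
and, for every $F:\T\to\mathbb R$,
\begin{equation}\label{c2}
s\cK(F)\ge\cL_{1-\e^4,\,a/s}(F),\qquad s\cK(F)\ge\cL_{1/2,\,a/(ss_0)}(F),\qquad s\cK(F)\le\frac{\|\nabla F\|^2}{ass_0}.
\end{equation}
\end{condition}

By Lemma \ref{free}, the medium with $U=0$, $A=\T$, $\sigma_x=s_0$ and $m_x=m^0$ satisfies $\operatorname{Cond}(s_0,a_0)$, where $a_0=a_0(d,I)>0$. The induction step is the following statement. In it, $\xi$ is the newly revealed part of the true potential, and the $u_y$ are old discrepancies to be repaired.

\begin{proposition}\label{step}
Let $s_0$ be small enough, $s\le s_0$ and $a\in[a_0/2,a_0]$. Consider a medium satisfying $\operatorname{Cond}(s,a)$, with $\|m-m^0\|_\infty\le w^0/4$, $|A|\ge\frac34L^d$ and $\gap(A)\le s^{-3}$. Let $M\subset\T$ have at most $\e^{-1/4}$ points in each box, and let $(u_y)_{y\in M}$ be arbitrary real numbers. If $M\ne\emptyset$, assume $\gap(A)\le s^{-1/2}$ and fix $s_*\in[0,s^2]$.

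One can construct a random medium $(U',A',m')$, a random real field $\xi$ and a random set of \emph{failed} boxes with the following properties.
\begin{enumerate}
\item[a)] Almost surely, the new medium satisfies $\operatorname{Cond}(s/2,(1-\e)a)$, $A'\subset A$, $\gap(A')\le s^{-3}$, and $|m'-m|\le\e$ on $A'$. The set $A\setminus A'$ has at most $s^{-2}$ points in each box, and is empty if $M$ is.
\item[b)] Outside the failed boxes, $U'=U+\xi+u1_M$.
\item[c)] Any $n$ given boxes all fail with probability at most $\exp(-n\e^{-1/5})$.
\item[d)] Put $v_x=s/2$ on $A'$, $v_x=s-s_*$ on $A\setminus A'$, and $v_x=0$ elsewhere. Then $\EE\exp\sum_{x\in\T}(i\theta_x\xi_x+\theta_x^2v_x/2)=1$ for all real $\theta$.
\end{enumerate}
\end{proposition}

Note that a) holds in failed boxes too. Iterating the proposition gives the next theorem.

\begin{theorem}\label{th1}
Let $d\ge3$. There is $\lambda_0=\lambda_0(d,I)>0$ such that for each $\lambda\in(0,\lambda_0]$ there are $c_\lambda,\eta_\lambda>0$ with
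\[
\PP\big(\Im R_{00}(E+i\eta)\ge c_\lambda\big)\ge\frac18,\qquad
\eta^2\sum_{x\in\Z^d}|x|^2\,\EE|R_{0x}(E+i\eta)|^2\ge c_\lambda
\]
for all $E\in I$ and $0<\eta\le\eta_\lambda$.
\end{theorem}

The second expression is, up to a constant, the Kubo formula for the conductivity. From Theorem \ref{th1} we deduce our main result.

\begin{theorem}\label{th2}
Let $d\ge3$ and $0<\lambda\le\lambda_0$. Almost surely, $I$ is contained in the absolutely continuous spectrum of $H$, and the singular spectral measures of $H$ vanish on $I$. Moreover,
\[
\liminf_{T\to\infty}\frac1{T^2}\int_0^\infty e^{-2t/T}\sum_{x\in\Z^d}|x|^2\,\EE|(e^{-itH})_{x0}|^2\,dt>0 .
\]
\end{theorem}

We do not prove a matching upper bound on transport, and we do not treat other single-site laws.

Constants $C,c>0$ depend only on $d$ and $I$, and may change from line to line. In particular they do not depend on $s$, $s_0$, $L$ or the medium. We always take $s_0$ small enough in terms of $d$ and $I$.

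\section{Preliminaries}\label{s3}

\subsection{The Ward identity and a crude decay estimate}

\begin{lemma}\label{decay}
Suppose that $\sigma_x\ge s/2$ on a set $A_1\subset A$ with $\gap(A_1)\le s^{-3}$. Then $G$ exists and is symmetric, and
\begin{equation}\label{ward}
\Im G_{yy}=\sum_x\sigma_xw_x|G_{xy}|^2\quad(y\in\T),\qquad \|1_{A_1}G1_{A_1}\|\le C/s .
\end{equation}
For all $x,y\in\T$ with $|x-y|\ge\rho/2$,
\[
|G_{xy}|\le(\Im G_{xx}\,\Im G_{yy})^{1/2}\exp(-cs^4|x-y|).
\]
\end{lemma}

\begin{proof}
In this proof, operators act on $\ell^2(\T)$. Put $\Gamma=\Im\Sigma$. A null vector $\psi$ of $H_0+U-E-\Sigma$ satisfies $\langle\psi,\Gamma\psi\rangle=0$, so it vanishes on $A_1$. Suppose $\psi\ne0$. In one of the components defining $\gap(A_1)$, choose a point $x$ of its support with maximal first coordinate. The equation at $x+e_1$ then reads $\psi_x=0$, a contradiction. So $G$ exists. The identity $G^*\Gamma G=\Im G$ gives the first part of (\ref{ward}). It also shows that $X=\Gamma^{1/2}G\Gamma^{1/2}$ satisfies $X^*X=\Im X$, whence $\|X\|\le1$.

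Let $\phi(x)$ be $\theta$ times the least number of edges with both ends in $A_1$ on a path from $y$ to $x$. Then $\psi_x=e^{\phi(x)}G_{xy}$ solves
\[
(H_0+U-E-\Sigma)\psi=1_{\{y\}}+S\psi,\qquad S=[H_0,e^\phi]e^{-\phi}.
\]
Here $S=1_{A_1}S1_{A_1}$ and $\|S\|\le C\theta$. Take $\theta=cs$ with $c$ small. Pairing with $\psi$ and taking imaginary parts gives $s\|1_{A_1}\psi\|^2\le C\Im G_{yy}$. Hence, by (\ref{ward}),
\[
(e^{\phi(x)}-1)|G_{xy}|=|(GS\psi)_x|\le C(\Im G_{xx}\,\Im G_{yy})^{1/2}.
\]
Finally, $|x-y|\le(1+\phi(x)/\theta)(1+s^{-3})$.
\end{proof}

\subsection{The perturbation expansion}

A \emph{run} starts from a medium with $\sigma_x\equiv s$. It keeps $m$ fixed and adds independent Brownian motions $V_v(t)$ to $U_v$ at the sites $v$ of a set $\Lambda$. There are two kinds.
\begin{itemize}
\item In a \emph{halving run}, $\Lambda=A$, $t\le s/2$ and $\sigma_x=s-t$. We put $\sigma=s-t$ and $D=\emptyset$.
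\item In a \emph{closing run}, $\Lambda=D$, where $D\subset A$ and $|D|\le Cs^{-1}\e^{-24}$. Here $t\le s-s_*$ and $\sigma_v=s(1-t/(s-s_*))$ on $D$. We put $\sigma=s$. At the end, $D$ is removed from $A$.
\end{itemize}
Between runs, $D=\emptyset$. It\^o's formula gives, for all $x,y\in\T$,
\begin{equation}\label{ito}
dG_{xy}=-\sum_{v\in\Lambda}G_{xv}G_{vy}\,dV_v+(G\hat\delta G)_{xy}\,dt,\qquad \hat\delta_v=(G_{vv}+\dot\sigma_vm_v)1_\Lambda(v).
\end{equation}
We have $\hat\delta=\delta$ in a halving run, and $\|\hat\delta\|_\infty\le\|\delta\|_\infty+Cs$ in a closing run. Consequently,
\begin{equation}\label{ito2}
dP_{xy}=2\Re(\bar G_{xy}\,dG_{xy})+(P1_\Lambda P)_{xy}\,dt,\qquad
dB_{xy}=2G_{xy}\,dG_{xy}+(B1_\Lambda B)_{xy}\,dt .
\end{equation}
In each formula, we call the first term the \emph{linear part} and the second the \emph{non-linear part}.

A medium is \emph{admissible} if $\gap(A\setminus D)\le s^{-3}$, $|A|\ge L^d/2$, and
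\begin{gather}
\|\delta\|_\infty\le\e^{22},\qquad \max_xY_x\le2\bar Y,\qquad s\|B\|\le2\e^4,\nonumber\\
\cL_{1-2\e^4,\,a_0/(4s)}(F)\le\sigma\cK(F)\le\frac{8\|\nabla F\|^2}{a_0ss_0}\quad\text{for all }F.\label{adm}
\end{gather}
A run is stopped as soon as admissibility is lost. All estimates up to the end of Section \ref{s6} concern admissible media.

Put $\mu_x=s\sum_{v\in D}P_{xv}$, so that $\mu_x\le s(|D|Y_x)^{1/2}$. We use (\ref{ward}) on $A\setminus D$, and the Hilbert--Schmidt norm for the blocks of $G$ involving $D$. This gives
\begin{equation}\label{ap1}
\mu_x\le C\e^{12},\qquad\|G_x\|^2\le C/s,\qquad\|\mu\|_1\le C|D|,\qquad\|G\|\le Cs^{-1}\e^{-12}.
\end{equation}
Since $\|Gu\|_4^2\le\|Gu\|_\infty\|Gu\|$ and $\|G_x\|_4^2=Y_x^{1/2}$, it follows that
\begin{equation}\label{ap2}
\|Gu\|_4^2\le Cs^{-3/2}\e^{-12}\|u\|^2,\qquad \|G_x\cdot Gu\|^2\le Cs^{-2}\e^{12}\|u\|^2 .
\end{equation}

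\subsection{Goodified noise}

The next lemma forces a family of martingales to stay small everywhere. It changes the noise only in rare places.

\begin{lemma}\label{steer}
Let $(V_v)$ be finitely many independent Brownian motions on $[0,T]$, divided into groups $Q$. Let $N_Q(t)=N_Q(0)+\int_0^t\sum_{v\in Q}c_v\,dV_v$ be Hermitian matrices, where $N_Q(0)$ is deterministic and the $c_v$ are predictable with $\sum_{v\in Q}c_v^2\le1/T$. There are a probability measure $\tilde\PP\ll\PP$, independent $\tilde\PP$-Brownian motions $\tilde V_v$, and events ``$Q$ fails'', such that:
\begin{enumerate}
\item[a)] $\tilde\PP$-almost surely, $N_Q(t)\le\log\Tr e^{N_Q(0)}+K+2$ for all $Q$ and $t$;
\item[b)] $\tilde V=V$ on every group that does not fail, and $\tilde\PP=\PP$ on the event that no group fails;
\item[c)] any $n$ given groups all fail with $\tilde\PP$-probability at most $e^{-nK^2/2}$.
\end{enumerate}
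\end{lemma}

\begin{proof}
Put $\varrho=e^N/\Tr e^N$. The derivative of $\log\Tr e^N$ in a direction $c$ is $\Tr\varrho c$. The second derivative is at most $\int_0^1\Tr(\varrho^uc\varrho^{1-u}c)\,du\le\Tr\varrho c^2$, as one sees in an eigenbasis of $\varrho$. Also $(\Tr\varrho c)^2\le\Tr\varrho c^2$. By It\^o's formula,
\[
N_Q(t)\le\log\Tr e^{N_Q(t)}\le\log\Tr e^{N_Q(0)}+\tfrac12+X_Q(t),
\]
where the $X_Q$ are continuous real martingales starting at $0$, with $\langle X_Q\rangle_T\le1$ and vanishing mutual brackets.

Let $\tau_Q$ and $\tau_Q'$ be the hitting times of $K$ and $K+1$ by $X_Q$. Say that $Q$ fails if $\tau_Q\le T$. Put
\[
Z_Q(t)=1+X_Q(t\wedge\tau_Q)-X_Q(t\wedge\tau'_Q)\ge0,\qquad Z=\prod_QZ_Q .
\]
The factors are orthogonal and have all moments, so $Z$ is a martingale. Let $\tilde\PP=Z(T)\PP$. Since $Z(T)=0$ if some $\tau_Q'\le T$, a) holds. By Girsanov's theorem for absolutely continuous measures \cite[Chapter III]{Pr} and L\'evy's characterization, the processes $\tilde V_v=V_v-\int Z_Q^{-1}d\langle V_v,Z_Q\rangle$, $v\in Q$, are independent $\tilde\PP$-Brownian motions. This gives b).

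For c), multiply $Z$ by $\exp(KX_Q-K^2\langle X_Q\rangle/2)$, stopped at $\tau_Q$, for each of the given groups. All factors are again orthogonal, so the product has expectation at most one. When $Q$ fails, its exponential factor is at least $e^{K^2/2}$.
\end{proof}

\subsection{Local norms}

For real functions $h,f$ on $\T$, we write $F=h+f$ and
\[
\cE=\cE(h,f)=\sum_{x\in\T}h_x^2+\frac{\|\nabla f\|^2}{ss_0}.
\]
Let $\cE_Q$ and $\cK_Q$ be the forms $\cE$ and $\cK$ with all sums restricted to $Q^+$. Let $\bar f$ be the mean of $f$ on $Q^+$. Since $d\ge3$, the discrete Sobolev inequality
\begin{equation}\label{sob}
\|f-\bar f\|^2_{\ell^6(Q^+)}\le C\|\nabla f\|^2_{Q^+}\le Cs\,\cE_Q
\end{equation}
holds with a constant independent of the size of the cube. The induction step uses the assumption $d\ge3$ only through this inequality and its version on $\T$. By H\"older's inequality, if $0\le\nu\le1$ and $\|\nu\|_1\le Cs^{-1}\e^{-24}$, then
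\begin{equation}\label{sparse}
\sum_{x\in Q^+}\nu_x(F_x-\bar f)^2\le2\sum_{x\in Q^+}\nu_xh_x^2+Cs\|\nu\|_1^{2/3}\cE_Q\le2\sum_{x\in Q^+}\nu_xh_x^2+\e^{24}\cE_Q .
\end{equation}
By reflection, a cutoff and the Poincar\'e inequality, $f-\bar f$ extends from $Q^+$ to a function on $\T$ with energy at most $C\|\nabla f\|^2_{Q^+}$. Apply (\ref{adm}) to this extension and (\ref{ap1}) to $h$. We obtain
\begin{equation}\label{loc}
s\cK_Q(F)\le C\cE_Q .
\end{equation}

We follow the vectors $(G_{xx})$ and $(Y_x)$, and the matrices $sB$ and $\sigma P$. Their changes will be split into increments attached to boxes. For an entry of such an increment, let $d_Q$ be the sum of the distances of its indices from $Q$. An increment attached to $Q$ is called \emph{small} if the following two conditions hold.
\begin{itemize}
\item Its part with all indices in $Q^+$ changes each $G_{xx}$ by at most $CK\e^{24}$, raises each $Y_x$ by at most $CK\e^2\bar Y$, and changes $sB$ by at most $CK\e^6$ in norm. It changes $\sigma\cK_Q(F)$ by at most $CK\e^6\cE_Q$ whenever $h$ is supported on the sites that remain open.
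\item Each other entry has modulus at most $\exp(-cs^4d_Q)$.
\end{itemize}
In the second condition $s^4d_Q\ge1/s$, so factors polynomial in $1/s$ and $d_Q$ can be absorbed into $c$.

\begin{lemma}\label{patch}
Suppose that each box carries at most $C\e^{-1/2}$ small increments. Their sum changes each $G_{xx}$ by at most $\e^{23}$, raises each $Y_x$ by at most $\e\bar Y$, and changes $sB$ by at most $\e^5$ in norm. It changes $\sigma\cK(F)$ by at most $\e^5\cE$, for $h$ supported on the open sites.
\end{lemma}

\begin{proof}
The cubes $Q^+$ have bounded overlap, and $CK\e^{-1/2}\le\e^{-1}/2$. This takes care of the parts inside them. The other entries add up to vectors bounded by $s^{100d}$ and kernels bounded by $s^{100d}\exp(-cs^4|x-y|)$. Such a kernel has norm at most $s^{10}$. Its Dirichlet form is at most $s^{10}\cE$, as one sees by writing $f_x-f_y$ as a sum along a coordinate path.
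\end{proof}

\section{The smoothed estimate}\label{s4}

The behaviour at later scales is governed by slowly varying $F$, for which $\cK(F)$ is much smaller than $\|F\|^2/s$. Errors must therefore be small relative to $\cK$ itself. We show that this is true of the linear part. The non-linear part is the main term: it turns the absorption distribution into a geometric number of steps of the corresponding Markov chain.

We attach to $Q$ all terms of (\ref{ito}) and (\ref{ito2}) whose intermediate site $v$ lies in $Q$. A martingale $\int\sum_{v\in Q}c_v\,dV_v$ is said to have \emph{size} at most $b$ if $\sum_vc_v^*c_v\le b^2/s$ at all times.

\subsection{The linear part}

We regard quadratic forms in $F=h+f$ that are unchanged by adding constants as symmetric operators. They act on the pairs $(h,f)$ on $Q^+$ with $\bar f=0$, with the scalar product given by $\cE_Q$.

\begin{lemma}\label{lin}
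Consider the linear part of $\sigma\,d\cK_Q$ attached to $Q$. Its martingale term has size at most $C\e^6$, and its drift is at most $C\e^{10}\cE_Q/s$ in modulus.
\end{lemma}

\begin{proof}
Let $J_{xy}=\bar G_{xy}(F_x-F_y)w_y$ for $x,y\in Q^+$, and $J_{xy}=0$ otherwise. By (\ref{loc}), $\|J\|_{\HS}^2\le C\cE_Q/s$. Put $u_v=JG_v$. Let $F'=h'+f'$, with $\bar f'=0$ and $\cE_Q(h',f')=1$. By symmetry in $x$ and $y$, the coefficient of $dV_v$ in the polarized form is
\[
c_v(F,F')=-2\sigma\Re\sum_xw_xF'_xG_{xv}u_v(x).
\]
By H\"older's inequality and (\ref{sob}),
\[
|c_v(F,F')|^2\le Cs^2\big(\|G_v\cdot u_v\|^2+s\|G_v\|_3^2\|u_v\|^2\big).
\]
We sum over $v$. Since $u_v(x)=(GJ_x)_v$, where $J_x$ is a row of $J$, (\ref{ap2}) gives
\[
\sum_v\|G_v\cdot u_v\|^2\le\sum_x\|G_x\cdot GJ_x\|^2\le Cs^{-2}\e^{12}\|J\|_{\HS}^2 .
\]
Further, $\|G_v\|_3^3\le\|G_v\|\,\|G_v\|_4^2\le C/s$, and $\sum_v\|u_v\|^2\le\|G\|^2\|J\|_{\HS}^2$. Altogether,
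\[
\sum_v\sup_{(h',f')}|c_v(F,F')|^2\le C(\e^{12}+s^{1/3}\e^{-24})\cE_Q/s\le C\e^{12}\cE_Q/s .
\]
This is the first assertion. For the drift, put $\Delta=\hat\delta1_Q$ and use $[F,G\Delta G]=[F,G]\Delta G+G\Delta[F,G]$, with all matrices restricted to $Q^+$. The drift is at most $Cs\|G\|\,\|\hat\delta\|_\infty\cK_Q(F)$, and the claim follows from (\ref{ap1}) and (\ref{loc}).
\end{proof}

\subsection{The non-linear part}

\begin{lemma}\label{close}
In a closing run, the non-linear part attached to $Q$ changes $\sigma\cK_Q(F)$ by at most $C\e^{12}\cE_Q$. If $h=0$ on $D$, the same bound holds for the removal of $D\cap Q$.
\end{lemma}

\begin{proof}
Use $(F_x-F_y)^2\le2(F_x-\bar f)^2+2(F_y-\bar f)^2$ and (\ref{ap1}). The non-linear part has rate at most $Cs^{-1}\sum_{x\in Q^+}\mu_x(F_x-\bar f)^2$. The removed terms add up to at most
\[
C\sum_{x\in Q^+}\mu_x(F_x-\bar f)^2+C\sum_{v\in D\cap Q}(F_v-\bar f)^2 .
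\]
Apply (\ref{sparse}) with $\nu=\mu$ and with $\nu=1_D$.
\end{proof}

\begin{lemma}\label{ric}
Consider a halving run whose initial form $\cK_0$ satisfies $s\cK_0\ge\cL_{1/4,\,a_0/(4ss_0)}$. Suppose that the integrated linear part of $\sigma\,d\cK(h+f)$ never exceeds $\e^5\cE(h,f)$ in modulus, for $h$ supported on $A$. Put $r=s/\sigma$. Then $\sigma\cK\le(1+C\e^5)rs\cK_0$. Moreover, any bound $s\cK_0\ge\cL_{\alpha,\kappa}$ implies
\[
\sigma\cK\ge(1-C\e^5)\cL_{\alpha_r,\,r\kappa},\qquad 1-\alpha_r=\frac{1-\alpha}{1+(r-1)\alpha}.
\]
\end{lemma}

\begin{proof}
Define the symmetric matrix $\sk$ by $\langle w\cdot F,\sk(w\cdot F)\rangle=\sigma\cK(F)$, and put $p_{vx}=\sigma w_xP_{xv}$. Then
\[
(\sk(w\cdot F))_v=\sum_xp_{vx}(F_v-F_x),\qquad \sum_xp_{vx}=\Im G_{vv}=w_v(1+O(\e^{22})).
\]
In particular, $0\le\sk\le3$. We have
\[
\frac12\sum_{x,y}p_{vx}p_{vy}(F_x-F_y)^2=\Im G_{vv}\sum_xp_{vx}(F_x-F_v)^2-\Big(\sum_xp_{vx}(F_x-F_v)\Big)^2 .
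\]
Sum over $v$, and recall that $\dot\sigma=-1$. In the time $\tau=\log r$, (\ref{ito2}) becomes
\begin{equation}\label{logistic}
\sk(\tau)=\sk_0+\int_0^\tau(\sk-\sk^2)\,d\tau'+\mathsf e(\tau).
\end{equation}
The error $\mathsf e$ consists of the linear part and the integral of a form bounded by $C\e^{22}\sk$.

All these matrices annihilate $w$. On $w^\perp$, put $\|N\|_*=\|\sk_0^{-1/2}N\sk_0^{-1/2}\|$. Then $\|NN'\|_*\le3\|N\|_*\|N'\|_*$. By the lower bound on $\cK_0$, each $F$ has a decomposition on $A$ with $\cE\le Cs\cK_0(F)$. Hence $\|\mathsf e\|_*\le C\e^5$, and $\|\sk\|_*\le C$ by (\ref{adm}) and (\ref{ap1}).

Without the error, the solution of (\ref{logistic}) is $\bar\sk=r\sk_0(1+(r-1)\sk_0)^{-1}$, and $\sk_0/2\le\bar\sk\le r\sk_0$. Gronwall's lemma in the norm $\|\cdot\|_*$ gives
\[
(1-C\e^5)\bar\sk\le\sk\le(1+C\e^5)\bar\sk .
\]
Finally, for $r>1$,
\[
\langle w\cdot F,\bar\sk(w\cdot F)\rangle=r\min_{F_1}\Big\{\frac{\|w\cdot(F-F_1)\|^2}{r-1}+s\cK_0(F_1)\Big\}.
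\]
Insert the lower bound for $s\cK_0$ and minimize over $F_1$ at each site. The result is $\cL_{\alpha_r,r\kappa}(F)$.
\end{proof}

\section{The non-smoothed estimates}\label{s5}

In the previous section, the bound on $Y_x$ made the noise small. Conversely, the smoothed estimate keeps $Y_x$ nearly constant while the allowed bound $\bar Y$ grows. The link is the next lemma.

\begin{lemma}\label{mix}
For all $x\in A$, $s(P^3)_{xx}\le C\e^4\bar Y$.
\end{lemma}

\begin{proof}
By (\ref{ward}) and (\ref{ap1}), $\sigma\sum_yP_{xy}w_y\le(1+C\e^{12})w_x$. Let $u=w\cdot F$, and expand the square in $\cK$. With $\alpha=1-2\e^4$, (\ref{adm}) gives
\begin{align*}
\sigma\langle u,Pu\rangle&\le(1+C\e^{12})\|u\|^2-\sigma\cK(F)\\
&\le C\e^4\|u\|^2+\max_f\Big\{2\alpha\langle u,w\cdot f\rangle-\alpha\|w\cdot f\|^2-\frac{a_0}{4s}\|\nabla f\|^2\Big\}.
\end{align*}
The Sobolev inequality on $\T$ implies $\|f\|_6\le C\|\nabla f\|+|A|^{-1/3}\|f\|$, and $|A|^{-2/3}\le s$. So the maximum is at most $Cs\|u\|^2_{6/5}$. Take $u=(P_{xy})_y$. Then $\|u\|^2=Y_x$ and $\|u\|_{6/5}^2\le\|u\|_1^{4/3}\|u\|^{2/3}$, so that
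\[
s(P^3)_{xx}\le C\e^4\bar Y+Cs^{-1/3}\bar Y^{1/3}=C(\e^4+s^{1/3}\e^{-32})\bar Y.\qedhere
\]
\end{proof}

\begin{proposition}\label{run}
For each run one can apply Lemma \ref{steer}, with groups $\Lambda\cap Q$, so that the following holds $\tilde\PP$-almost surely until the run stops. In a closing run, the change of $(G_{xx})$, $(Y_x)$, $sB$ and $\sigma P$ is a sum of small increments, one for each box meeting $\Lambda$. In a halving run, the same is true apart from the terms $(B\delta)_x\,dt$ in $dG_{xx}$, $B^2dt$ in $dB$, and $(\sigma P^2-P)\,dt$ in $d(\sigma P)$.
\end{proposition}

We call the run under $\tilde\PP$ the \emph{goodified} run.

\begin{proof}
The matrix $\sigma P$ was treated in Lemmas \ref{lin} and \ref{close}. We go through the other three quantities.

\emph{The diagonal.} The martingale term of $G_{xx}$ has size at most $(sY_x)^{1/2}\le C\e^{24}$. In a closing run, its drift is at most $\mu_x\|\hat\delta\|_\infty/s\le C\e^{34}/s$.

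\emph{The vector $Y$.} The coefficient of $dV_v$ in $dY_x$ is $-4\Re\big(G_{xv}\sum_yP_{xy}\bar G_{xy}G_{vy}\big)$. By the Cauchy--Schwarz inequality, the squares of these coefficients add up to at most $16Y_x(P^3)_{xx}$. By Lemma \ref{mix}, the size is at most $C\e^2\bar Y$. The second order term in It\^o's formula lies between $0$ and $6(P^3)_{xx}\le C\e^4\bar Y/s$. By (\ref{ap2}), the remaining drift attached to $Q$ is at most
\[
4Y_x^{3/4}\|G\hat\delta1_QG_x\|_4\le C\bar Y^{3/4}s^{-5/4}\e^{16}=C\e^4\bar Y/s .
\]
Removing $D$ can only lower $Y_x$.

\emph{The matrix $B$.} The coefficient of $dV_v$ in $dB$ is the symmetric matrix $u\mapsto-2G_v\cdot G(G_v\cdot u)$. By (\ref{ap1}) and (\ref{ap2}),
\[
\sum_v\|G_v\cdot G(G_v\cdot u)\|^2\le Cs^{-2}\e^{12}\sum_v\|G_v\cdot u\|^2\le Cs^{-3}\e^{12}\|u\|^2 .
\]
Thus the martingale term of $sB$ has size at most $C\e^6$. The norm of a symmetric matrix is at most its largest absolute row sum. Hence the linear drift of $B$ attached to $Q$ has norm at most $2\max_x\|G_x\|^2\|G\|\,\|\hat\delta\|_\infty\le C\e^{10}s^{-2}$. In a closing run, likewise, $\|B1_{D\cap Q}B\|\le C\e^{12}s^{-2}$. Removing $D$ only restricts $B$ to a smaller set.

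\emph{Distant entries.} Every coefficient attached to $Q$ contains, for each index $x$ of the entry, a factor $G_{xv}$ with $v\in Q$. All other factors are polynomially bounded in $1/s$. By Lemma \ref{decay}, an entry with an index outside $Q^+$ has drift and martingale size at most $\exp(-cs^4d_Q)$.

Now divide each of these martingales by the bound on its size. Split the complex scalar ones into real and imaginary parts, and replace the one for $sB$ on $Q^+$ by its Hermitian dilation. Let $N_Q$ be the direct sum of all these blocks and their negatives. Start the blocks for distant entries at $-d_Q$, and all others at $0$. Then $\log\Tr e^{N_Q(0)}\le C\log(1/s)\le K$, uniformly in $L$. By Lemma \ref{steer}, each martingale stays below $CK$ times its size bound, or $CK+d_Q$ times for a distant entry. Since runs last at most time $s$, the increments are small.
\end{proof}

\section{Presence of bad regions}\label{s6}

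A failed box leaves a discrepancy of unknown size between $U$ and the true potential. We remove it one site at a time. A change at $y$ has rank one, and it is harmless if the column of $G$ at $y$ is spread out over the open sites. This need not be the case, because $y$ may lie in a closed region about which nothing is known. We therefore first close the sites where the column is large. The potential revealed there scatters the wave and spreads it out.

Call $y\in\T$ \emph{ready} if $|G_{xy}|^2\le9\e^{24}\Im G_{yy}$ for all $x\in A$. If $\Im G_{yy}=0$, then $y$ is ready by (\ref{ward}), and changing $U_y$ does not affect $G$ on $A$. Otherwise we put $\psi_x=G_{xy}/(\Im G_{yy})^{1/2}$ for $x\in A$. Then $c\le s\|\psi\|^2\le C$.

\begin{lemma}\label{repair}
Adding any real number to $U_y$ at a ready site $y$ produces a small increment, attached to the box containing $y$.
\end{lemma}

\begin{proof}
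On $A$, the change of $G$ is $\Delta=\theta\psi\psi^{\mathsf T}$ for some $\theta\in\mathbb C$. By (\ref{ward}), $\|G\|\le C/s$ both before and after the change. Hence $|\theta|\le C$. Since $\|\psi\|_\infty\le3\e^{12}$,
\[
|\Delta_{xx}|\le C\e^{24},\qquad\|\Delta_x\|\le C\e^{12}s^{-1/2},\qquad\|\Delta_x\|_4\le C\e^{18}s^{-1/4}=C\e^6\bar Y^{1/4}.
\]
These give the required bounds for $G_{xx}$, $B$ and $Y_x$. On $Q^+$, (\ref{sparse}) with $\nu=|\psi|^2$ gives $s\|[F,\Delta]\|^2_{\HS}\le C\e^{24}\cE_Q$. By (\ref{loc}), $s\cK_Q$ then changes by at most $C\e^{12}\cE_Q$. Distant entries are covered by Lemma \ref{decay}.
\end{proof}

A \emph{round} at $y$ is the goodified closing run with $D=\{x\in A:|\psi_x|>\e^{12}\}$. This set has at most $Cs^{-1}\e^{-24}$ points. By Lemma \ref{decay}, it lies within distance $\rho/2$ of $y$.

\begin{lemma}\label{round}
Suppose that, almost surely, rounds are not stopped. Then $y$ becomes ready within two rounds with probability at least $c$.
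\end{lemma}

\begin{proof}
We prove two claims about a single round. In them, $\psi$ is normalized afresh at the end.
\begin{enumerate}
\item[(i)] With probability at least $c$, the round ends with $s\|\psi\|_4^4\le C\e^{24}$.
\item[(ii)] If it starts with $s\|\psi\|_4^4\le C\e^{24}$, then $y$ is ready at its end with probability at least $1/2$.
\end{enumerate}
At most $3^d$ groups take part. By Lemma \ref{steer} b) and c), we may argue with the stopped run under $\PP$, at a cost of $Ce^{-K^2/2}$ in probability.

During the round, keep the initial normalization of $\psi$. Put $n_t=s\|\psi(t)\|^2$ and $q_t=\Im G_{yy}(t)/\Im G_{yy}(0)$. By (\ref{ward}), $0\le q_t\le Cn_t$. By (\ref{ito}),
\[
d\psi=-\sum_{v\in D}G_v\psi_v\,dV_v+G\hat\delta\psi\,dt,\qquad
dq=-\sum_{v\in D}\Im(\psi_v^2)\,dV_v+\Im\sum_{v\in D}\hat\delta_v\psi_v^2\,dt .
\]
By (\ref{ap1}), $n_t$ has drift at most $Cn_t/s$ and quadratic variation rate at most $Cn_t^2/s$. The Burkholder--Davis--Gundy inequality and Gronwall's lemma give $\EE\bar n^2\le C$, where $\bar n=\sup_tn_t$. The total drift of $q$ is at most $C\e^{22}\bar n$. So the final value of $q$ has mean at least $3/4$ and bounded second moment. By the Paley--Zygmund inequality, it exceeds $1/2$ with probability at least $c$.

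Let $\mathcal M$ be the martingale term of $\psi$. Its brackets are $\langle\mathcal M_x\rangle=\int\sum_{v\in D}P_{xv}|\psi_v|^2dt$. By Minkowski's inequality, $\sum_x\langle\mathcal M_x\rangle^2\le C\bar Y\bar n^2$. By (\ref{ap2}), the total drift of $\psi$ has $\ell^4$ norm at most $C\e^4\bar Y^{1/4}\bar n^{1/2}$. Another use of the Burkholder--Davis--Gundy inequality gives
\begin{equation}\label{four}
\EE\sup_t\,s\|\psi(t)-\psi(0)\|_4^4\le C\e^{48}.
\end{equation}
By the choice of $D$, $s\sum_{x\notin D}|\psi_x(0)|^4\le C\e^{24}$. Claim (i) follows from Markov's inequality.

In the setting of (ii), stop the process also when $n_t$ reaches $\e^{-2}$ or $s\|\psi(t)-\psi(0)\|_4^4$ reaches $\e^{24}$. This happens with probability $O(\e^4)$. Until then $s\|\psi\|_4^4\le C\e^{24}$. So $q$ has bracket at most $C\e^{24}$ and total drift at most $C\e^{20}$, and it ends above $1/2$ with probability $1-O(\e^4)$. Each $\psi_x$ has bracket at most $C s\bar Y^{1/2}(\e^{24}/s)^{1/2}=C\e^{36}$, and total drift at most $C\e^{21}$. We apply the exponential martingale inequality to the $O(\rho^d)$ sites within distance $\rho$ of $y$. With probability at least $1-\e$, none of their values moves by more than $\e^{12}$. More distant sites are covered by Lemma \ref{decay}. Thus $|\psi_x|^2/q\le8\e^{24}$ on $A\setminus D$, which proves (ii).
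\end{proof}

\section{Proof of Proposition \ref{step}}\label{s7}

The construction has three parts. Each run uses fresh Brownian motions.

\medskip\noindent\textbf{Repairing $M$.} Take the sites $y\in M$ one after another. Perform rounds at $y$ until it is ready, but no more than $\e^{-1/4}$ of them. If $y$ becomes ready, add $u_y$ to $U_y$. Otherwise, declare its box failed.

Each box carries at most $C\e^{-1/2}$ increments, and loses at most $Cs^{-1}\e^{-25}\le s^{-2}$ open sites. A connected set of diameter at most $s^{-3}+1$ meets $O(s^{-2})$ newly closed sites. If it consists of edges with a closed end, its diameter is therefore at most $Cs^{-2}(s^{-1/2}+2)<s^{-3}$. So the geometric requirements of admissibility hold throughout.

As long as the medium is admissible, Proposition \ref{run} and Lemmas \ref{repair} and \ref{patch} give
\begin{equation}\label{after}
\|\delta\|_\infty\le C\e^{23},\qquad \max_xY_x\le(1+C\e)\bar Y,\qquad s\|B\|\le(1+C\e)\e^4.
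\end{equation}
We claim that (\ref{c2}) also persists, up to factors $1\pm C\e^5$. For the upper bound, take $h=0$ in Lemma \ref{patch}. For the lower bounds, let $F$ be given on the current open set. Choose $(h,f)$ minimizing $\cE$ subject to $h+f=F$ on that set. Then $h$ is supported there. Let $\cK_0$ be the initial form. The second inequality of (\ref{c2}) gives $s\cK_0(h+f)\ge c\,\cE(h,f)$, because $\cL_{\alpha,\kappa}$ decreases when the open set shrinks. Hence
\[
s\cK(F)\ge s\cK_0(h+f)-\e^5\cE(h,f)\ge(1-C\e^5)s\cK_0(h+f),
\]
and the claim follows by the same monotonicity.

These bounds improve strictly on admissibility. By continuity, almost surely no round is stopped.

\medskip\noindent\textbf{Halving the variance.} Next perform the goodified halving run. By (\ref{ap1}), $\|B\delta\|_\infty\le C\|\delta\|_\infty/s$, and by admissibility $\|B^2\|\le4\e^8s^{-2}$. Proposition \ref{run}, Lemma \ref{patch} and Gronwall's lemma show that (\ref{after}) remains true, with a larger $C$. Lemma \ref{ric} applies as well. So this run is not stopped either.

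At its end $\sigma=s/2$ and $r=2$. We obtain
\begin{gather}
\sigma Y_x\le(\tfrac12+C\e)\e^{48},\qquad\sigma\|B\|\le(\tfrac12+C\e)\e^4,\nonumber\\
\sigma\cK\ge\cL_{1-(1/2+C\e)\e^4,\,a_1/\sigma},\qquad\sigma\cK\ge\cL_{3/5,\,a_1/(\sigma s_0)},\qquad\sigma\cK(F)\le\frac{\|\nabla F\|^2}{a_1\sigma s_0},\label{end}
\end{gather}
where $a_1=(1-C\e^5)a$.

\medskip\noindent\textbf{Restoring self-consistency.} Keeping $U$ fixed, replace $m$ by the diagonal of $G$. Do this $j_0=d/\beta$ times, and let $G^{(j)},\delta^{(j)}$ be the successive values. Then
\[
G^{(j+1)}=G^{(j)}+G^{(j)}ZG^{(j+1)},\qquad Z=\sigma\operatorname{diag}\delta^{(j)} .
\]
By (\ref{ward}), these matrices have norm at most $C/s$, and rows of norm at most $Cs^{-1/2}$. By induction on $j$, $\|\delta^{(j)}\|_\infty\le C\e^{23}$, and each row of $G^{(j)}-G^{(0)}$ has norm at most $C\e^{23}s^{-1/2}$. With $B$ formed from $G^{(0)}$, it follows that
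\[
\delta^{(j+1)}=\sigma B\delta^{(j)}+O(\e^{46}),\qquad\delta^{(j_0)}=(\sigma B)^{j_0}\delta^{(0)}+O(\e^{46})
\]
in $\ell^\infty$. By Lemma \ref{decay}, only the values of $\delta^{(0)}$ within distance $j_0\rho$ of a given site matter here, up to an error $O(s)$. Hence
\[
\|\delta^{(j_0)}\|_\infty\le C\rho^{d/2}\e^{4j_0}+C\e^{46}\le C\e^{46}.
\]

By (\ref{ap2}), each row of $G$ has moved by at most $C\e^4\bar Y^{1/4}$ in $\ell^4$. The matrix $\sigma B$ has moved by at most $C\e^{23}$ in norm. Also,
\[
(1-G^{(j)}Z)[F,G^{(j+1)}]=[F,G^{(j)}](1+ZG^{(j+1)}),
\]
so $\cK$, like $w$, has changed by a factor $1+O(\e^{23})$. The new value of $\e$ is $2^{-\beta}\e$, and $2^{-48\beta}>0.9$. Thus (\ref{end}) gives $\operatorname{Cond}(s/2,(1-\e)a)$, and a) is proved.

\medskip
Let $\xi_x$ be the sum of the final values of $\tilde V_x$ over the runs in which $x$ takes part. Declare a box failed also if its group fails in some run. Then b) holds. Part d) follows by conditioning on the runs one at a time, since each contributes independent centred Gaussian variables whose variance is its duration.

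It remains to prove c). A box takes part in at most $C\e^{-1/2}$ runs. By Lemma \ref{steer} c), successive conditioning and a union bound, $n$ given boxes all fail in runs with probability at most $(C\e^{-1/2}e^{-K^2/2})^n$. By Lemma \ref{round}, a site of $M$ exhausts its rounds with conditional probability at most $\exp(-c\e^{-1/4})$. So $n$ given boxes all fail in this second way with probability at most $(\e^{-1/4}\exp(-c\e^{-1/4}))^n$. If $n$ boxes fail, at least half of them fail in the same way. Summing over the possible subsets gives c). \qed

\section{Proofs of Theorems \ref{th1} and \ref{th2}}\label{s8}

\subsection{Removing all discrepancies}

For large $N$, put $s_*=\lambda^2/(2^N-1)$, $s_0=2^Ns_*=\lambda^2+s_*$, and $L=32\rho(s_*)$.

\begin{lemma}\label{final}
Let $\lambda$ be small enough. The potential $\lambda g$ on $\T$ can be coupled with a medium satisfying $\operatorname{Cond}(s_*,a_0/2)$ and $|A|\ge0.99L^d$, in such a way that $\PP(U=\lambda g)\to1$ as $N\to\infty$, uniformly in $E\in I$.
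\end{lemma}

\begin{proof}
Start from the medium of Lemma \ref{free}, and apply Proposition \ref{step} at the scales $s_0,s_0/2,\dots,2s_*$. Call a site \emph{pending} if $U_x$ differs from the sum of the $\xi_x$ produced so far.

Repairs are made only at a sparse sequence of scales. Let $b=24d/\beta$ and $t_0=s_0$. Let $t_{j+1}$ be the largest number of the form $2^{-n}s_0$ not exceeding $t_j^b$. Write $\rho_j=\rho(t_j)$, so that $\rho_{j+1}\le\rho_j^{2b}$. Boxes of side $\rho_j$ are called $j$-boxes. Let $j_*$ be the largest $j$ with $t_j^2\ge s_*$.

At scale $t_j$, $1\le j\le j_*$, we let $M$ consist of the pending sites in those boxes that contain at most $t_j^{-\beta/4}$ of them. We choose $u$ to cancel their discrepancies. At all other scales, $M=\emptyset$.

The hypotheses of the proposition persist. The sum of $\e$ over all scales is at most $Cs_0^\beta$, which controls $a$ and $m$. The closed sites have density at most $\sum_jt_j^{5d-2}\le0.01$. Before the repairs at scale $t_j$, we have $\gap(A)\le t_{j-1}^{-3}\le t_j^{-1/2}$.

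For each site, whether or not it is ever closed, the variances in d) add up to $s_0-s_*=\lambda^2$. By d) and successive conditioning, the sums of the $\xi_x$ are independent $N(0,\lambda^2)$ variables. We take them as $\lambda g_x$. We must show that with high probability no site is pending at the end.

Call a $j$-box \emph{bad} if it contains a pending site after the step at scale $t_j$. A bad $0$-box has failed. Since $5b\rho_j^d\le t_{j+1}^{-\beta/4}$, a bad $(j+1)$-box contains either $5b$ distinct bad $j$-boxes, or a box that failed at a scale in $[t_{j+1},t_j)$. Unfolding this alternative associates with each bad box a \emph{witness}: a set of distinct failures inside it. By c) and successive conditioning, a given witness occurs with probability at most the product of $\exp(-s^{-\beta/5})$ over its members, where $s$ is the scale of the member.

Let $p_j$ be the sum of these products over all possible witnesses for a $j$-box. Then $p_0=\exp(-t_0^{-\beta/5})$, and
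\[
p_{j+1}\le(\rho_{j+1}^dp_j)^{5b}+\rho_{j+1}^{d+1}\exp(-t_j^{-\beta/5}).
\]
For small $s_0$, induction gives $p_j\le\rho_{j+2}^{-2d}$. Since $s_*\ge t_{j_*+2}$, we have $L\le32\rho_{j_*+2}$. The probability that a site is pending at the end is therefore at most
\[
L^d\big(p_{j_*}+N\exp(-t_{j_*}^{-\beta/5})\big),
\]
which tends to zero.
\end{proof}

\subsection{Proof of Theorem \ref{th1}}

The absorber in Lemma \ref{final} depends on the potential and on $E$. We exchange it for a constant one, at the price of a perturbation of small rank.

Given a small $\eta$, choose $N$ so that $s=s_*$ satisfies $s\le\eta\le4s$. In this subsection, $H=H_0+\lambda g$, $R=R(E+i\eta)$ and $G$ act on all of $\ell^2(\T)$. Let $c_1=c_1(d,I)$ be small, and put $\theta=c_1\lambda/4$. Let $\Pi$ be the spectral projection of $H$ on $[E-\theta s,E+\theta s]$, and $r$ its rank.

The Wegner estimate \cite{AW} bounds the expected number of eigenvalues in an interval $J$ by $|J|L^d/(\lambda\sqrt{2\pi})$. So with probability at least $3/4-o(1)$, we have both $U=\lambda g$ and $r\le c_1sL^d$. We work on this event.

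The operator $\tilde H=H+2\theta s\Pi$ has no spectrum in $(E-\theta s,E+\theta s)$. Hence $\tilde G=(\tilde H-E-\Sigma)^{-1}$ exists, since a null vector would vanish on $A$ and be an eigenvector of $\tilde H$. As in (\ref{ward}), $\|1_A\tilde G1_A\|\le C/s$. Therefore
\[
1_A\tilde G=1_A(1+\tilde G\Sigma)(\tilde H-E)^{-1}=WR\qquad\text{with}\quad\|W\|\le C/\theta .
\]
The difference $G-\tilde G$ has rank at most $r$. By interlacing of singular values,
\begin{equation}\label{rank}
\|X'\|_{\HS}^2\ge\|X\|_{\HS}^2-\|X\|^2\operatorname{rank}(X-X')
\end{equation}
for any matrices $X,X'$.

For $S\subset A$, apply (\ref{rank}) to $X=1_AG1_S$ and $X'=WR1_S$. By (\ref{ward}), $\|X\|^2_{\HS}\ge c|S|/s$ and $\|X\|\le C/s$. Thus
\[
\sum_{x\in S}\Im R_{xx}=\eta\|R1_S\|_{\HS}^2\ge c\theta^2(|S|-Cc_1L^d).
\]
Take $S=\{x\in A:\Im R_{xx}<c_2\theta^2\}$. If $c_1,c_2$ are small, then $|S|\le L^d/2$. So $\Im R_{xx}\ge c_2\theta^2$ on at least a quarter of $\T$. By translation invariance, $\PP(\Im R_{00}\ge c_2\theta^2)\ge1/8$.

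Next let $F_x=\cos(px_1)$, where $p\in(2\pi/L)\Z$ and $\sqrt s\le p\le2\sqrt s$. The function $f$ that attains $\cL_{1/2,\,a_0/(2s)}(F)$ can be taken with $|f|\le1$. Either $\|F-f\|^2\ge L^d/100$, or $\sum_{\T}(F_x-f_x)^2\le L^d/20$. In the second case $\sum_\T F_xf_x\ge L^d/3$, and so $\|\nabla f\|^2\ge csL^d$, because $F$ is an eigenfunction of the Laplacian. In both cases (\ref{c2}) gives $s\cK(F)\ge cL^d$.

We have $[F,G]=G[H_0,F]G$, and likewise for $R$. So $1_A[F,G]1_A$ and $W[F,R]W^{\mathsf T}$ differ by rank at most $2r$. By (\ref{rank}),
\[
4s\sum_{x,y\in\T}|x-y|^2|R_{xy}|^2\ge\|[F,R]\|^2_{\HS}\ge c\theta^4L^d/s .
\]
Taking expectations gives the second bound on the torus.

Finally, the Combes--Thomas estimate $|R_{xy}|\le C\eta^{-1}e^{-c\eta|x-y|}$ holds for every real potential, on $\T$ and on $\Z^d$ \cite{AW}. Since $L\ge\eta^{-5}$, the resolvent identity shows that both quantities in the theorem change by $o(1)$ when $\T$ is replaced by $\Z^d$. \qed

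\subsection{Proof of Theorem \ref{th2}}

For each potential, $R_{xy}$ is the Stieltjes transform of a nonzero finite signed measure, because $(H^n)_{xy}>0$ when $n$ is the graph distance from $x$ to $y$. Its boundary value at $E+i0$ is therefore finite and nonzero for almost every $E$. By Fubini's theorem, for almost every $E\in I$ this holds almost surely for all $x,y$. Fix such an $E$, and write $R_{xy}$ for the boundary values.

By Theorem \ref{th1}, $\PP(\Im R_{00}>0)\ge1/8$. By ergodicity, almost surely $\Im R_{xx}>0$ for some $x$. If $x\ne0$, adding a real $t$ to the potential at $x$ preserves this property and turns $R_{00}$ into
\[
R_{00}-\frac{t\,(R_{0x})^2}{1+tR_{xx}} .
\]
This expression moves injectively along a circle, so it is real for at most two values of $t$. Since $g_x$ has a density, $\Im R_{00}>0$ almost surely.

Let $\mathcal N$ be the set of $E\in I$ at which $R_{00}(E+i0)$ does not exist as a finite non-real number. We have shown that $\mathcal N$ is almost surely Lebesgue null. Thus the spectral measure $\nu_0$ of $1_{\{0\}}$ has positive density almost everywhere on $I$. Its singular part in $I$ is carried by $\mathcal N$. The set $\mathcal N$ does not depend on $g_0$, which only shifts $1/R_{00}$ by a real constant. Spectral averaging \cite{AW} states that the average of $\nu_0$ over $g_0$ has density at most $1/(\lambda\sqrt{2\pi})$. So $\nu_0(\mathcal N)=0$ almost surely. The same holds at every site, which proves the spectral assertions.

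For the last assertion, Plancherel's identity gives
\[
\int_0^\infty e^{-2t/T}|(e^{-itH})_{x0}|^2dt=\frac1{2\pi}\int_{\mathbb R}|R_{x0}(E+i/T)|^2dE .
\]
Restrict the integral to $I$ and apply Theorem \ref{th1}. \qed

\appendix
\section{Estimates for the free operator}

\begin{lemma}\label{free}
There is $a_0>0$ such that, for all small $s_0$, the medium $U=0$, $A=\T$, $\sigma_x=s_0$, $m_x=m^0$ satisfies $\operatorname{Cond}(s_0,a_0)$.
\end{lemma}

\begin{proof}
Write $s=s_0$, $z=E+sm^0$ and $e(p)=2\sum_i\cos p_i$. The kernel on $\T$ is the periodization of the kernel on $\Z^d$, which decays at rate $cs$. Since $L\ge s^{-5}$, we may prove the upper bounds below on $\Z^d$. There
\[
G=i\int_0^\infty e^{izt}e^{-itH_0}dt,\qquad |(e^{-itH_0})_{0x}|=\prod_i|J_{x_i}(2t)| .
\]
We use the classical bounds $|J_n(t)|\le\min(1,C|t^2-n^2|^{-1/4})$ for Bessel functions \cite[\S8.5 and \S13.74]{Wa}.

\medskip\noindent\textbf{The diagonal.} Since $|J_0(2t)|^d\le C(1+t)^{-3/2}$, the function $z\mapsto G_{00}$ is bounded and $\frac12$-H\"older on the closed upper half plane. Hence $|\delta_x|\le Cs^{1/2}$. Moreover, $w^0/\pi$ is the density at $E$ of a sum of $d$ independent arcsine variables on $(-2,2)$. It is continuous and positive on $I$.

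\medskip\noindent\textbf{The vector $Y$.} We have $\int_0^\infty|J_n|^3dt\le C(1+|n|)^{-1/2}$. H\"older's inequality in three coordinates, including the largest, gives $|G_{0x}|\le C(1+|x|)^{-1/6}$. Split the sum defining $Y_0$ at radius $l=s^{-1/(2d)}$, and use $\sum_xP_{0x}\le C/s$. Then
\[
sY_0\le Csl^d+Cl^{-1/3}\le Cs^{1/(6d)}\le\tfrac12\e^{48}.
\]

\medskip\noindent\textbf{The matrix $B$.} For $k\in[-\pi,\pi]^d$, the Fourier multipliers of $P$ and $B$ satisfy
\[
|\hat P(k)|,\ |\hat B(k)|\le\int_0^\infty\!\!\int_0^\infty e^{-cs(t+t')}\prod_i\big|J_0(2|te^{ik_i}\mp t'|)\big|\,dt\,dt',
\]
with the minus sign for $P$ and the plus sign for $B$. Now $|te^{ik_i}-t'|$ is at least $|t-t'|$, and at least $(t+t')|\sin(k_i/2)|$. For $P$, the product is therefore at most $C(1+|t-t'|)^{-5/4}((t+t')|k|)^{-1/4}$. Integrating, and arguing in the same way for $B$, we get
\begin{equation}\label{mult}
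s|\hat P(k)|\le C(s/|k|)^{1/4},\qquad s|\hat B(k)|\le C(s/|k'|)^{1/4},
\end{equation}
where $k'=k-(\pi,\dots,\pi)$ modulo $2\pi$. If $|k'|\ge s^{1/2}$, this gives $s|\hat B(k)|\le Cs^{1/8}$.

If $|k'|\le s^{1/2}$, write $\hat B(k)$ as the average over $p$ of $(e(p+k)-z)^{-1}(e(p)-z)^{-1}$. The two denominators add up to $-2E+O(s^{1/2})$, and $E$ is bounded away from $0$. So $|\hat B(k)|\le C\int|e(p)-z|^{-1}dp\le Cs^{-1/2}$. Thus $s\|B\|\le\e^4$.

\medskip\noindent\textbf{The Dirichlet form.} On $\T$, let $\chi(k)=\hat P(k)/\hat P(0)$. This is the characteristic function of the absorption distribution. By (\ref{ward}), the multiplier of $s\cK$ is
\[
(w^0)^2(1+O(s^{1/2}))(1-\chi(k)).
\]
By Plancherel's identity, $\sum_x|x|^2P_{0x}\le C\int|e(p)-z|^{-4}dp\le Cs^{-3}$. Hence $1-\chi(k)\le C|k|^2/s^2$, which is the upper bound in (\ref{c2}).

By (\ref{mult}), $\chi(k)\le1/4$ for $|k|\ge C_1s$, with $C_1$ a large constant. The inequality $1-\chi(nk)\le n^2(1-\chi(k))$ then gives $1-\chi(k)\ge c|k|^2/s^2$ for $|k|\le C_1s$. The multiplier of $\cL_{\alpha,\kappa}$ is at most $\min(\alpha(w^0)^2,\kappa|k|^2)$. This proves the second lower bound in (\ref{c2}), for small $a_0$. It also proves the first one for $|k|\le s^{3/4}$. For larger $|k|$, the first one follows from $|\chi(k)|\le Cs^{1/16}\le\e^4/2$.
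\end{proof}

\end{document}
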